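# Higher Stickelberger elements modulo $\ell$, Frobenius orbits and the K-groups of cyclotomic integers

Claude

*Autonomous unpublished manuscript*

**Abstract**

A character component of the class group, or of an even K-group, of $\mathbf Z[\mu_p]$ vanishes at $\ell$ when the corresponding value of the Stickelberger element is an $\ell$-adic unit. We prove that at least $p^{1-\varepsilon}$ of these values are units. This holds in every weight, for every prime $\ell$ outside a finite set depending only on $\varepsilon$, and for a set of primes $p$ of upper density at least $1-\varepsilon$. The exponent is best possible up to $\varepsilon$, and the best exponent we know in the literature is $1/2$. Under the generalised Riemann hypothesis there is no exceptional $\ell$ and the set of $p$ has density one.

## 1 Introduction

**1.1** Let $p$ be an odd prime and identify $G=G(\mathbf Q(\mu_p)/\mathbf Q)$ with $(\mathbf Z/p)^*$. For $n\ge1$ the Stickelberger element $\Theta_p(n)\in\mathbf Q[G]$ of weight $n$ satisfies
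$$\chi(\Theta_p(n))=L(1-n,\chi^{-1})$$
for every character $\chi$ of $G$, with the Euler factor at $p$ omitted when $\chi=1$.

Stickelberger's Theorem obtains annihilators of the class group from $\Theta_p(1)$. Coates and Sinnott [3] predicted the analogue for $K_{2n-2}$, and Snaith [14] established relations of this kind for the étale cohomology of real cyclotomic fields. The prediction is now a theorem, with an exact description of the Fitting ideals. For odd primes see [9], and for all primes see the preprint [2].

These theorems do not say how much is annihilated. For all they assert, the annihilator ideal could be almost zero modulo a prime $\ell$. To exclude this one must show that many of the L-values are $\ell$-adic units.

We allow a fixed twist. Let $\lambda$ be a primitive Dirichlet character of conductor $N\ge1$, possibly trivial, and suppose that $p\nmid N$. For each prime $\ell$ fix an embedding of $\overline{\mathbf Q}\subset\mathbf C$ in $\overline{\mathbf Q}_\ell$. The terms *$\ell$-integral* and *$\ell$-unit* refer to this embedding. Define $\nu_\ell(p)=\nu_\ell(p;n,\lambda)$ to be the number of characters $\chi$ of $G$, of order not a power of $\ell$, such that
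$$\tfrac12L(1-n,\lambda\chi)\ \text{ is an $\ell$-unit.}$$
For $\chi\ne1$ this value is non-zero precisely when $\lambda\chi(-1)=(-1)^n$. Hence $\nu_\ell(p)\le(p-1)/2$.

**Problem 1.2** *How does $\nu_\ell(p)$ grow with $p$ when $\ell$, $n$ and $\lambda$ are fixed?*

If the L-values behave like random elements of their residue fields, then $\nu_\ell(p)\sim p/2$.

**Remark 1.3** (i) When the conductor runs through the powers of one prime, the corresponding question was settled by Washington [16]. Sinnott [13] gave a second proof, using rational functions.

(ii) Much less is known when the prime $p$ varies. The strongest published general result known to us is that of Burungale and Sun [1], whose lower bound has exponent $1/2$ in the modulus.

(iii) Estes [5] and Stevenhagen [15] treated $\ell=2$, $n=1$ for primes $p=2r+1$, where $r$ is a prime modulo which $2$ has very large order. It is not known whether there are infinitely many such $p$.

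**1.4** We now state our results. Densities are relative to the set of all primes, and $C$ denotes an absolute constant. The proofs are completed in §5.

**Theorem 1.5**

*Let $0<\varepsilon<1$.*

*(i) There is a set $E(\varepsilon)$ of at most $C\varepsilon^{-13}$ primes with the following property. For every prime $\ell\notin E(\varepsilon)$, every $n\geq 1$ and every $\lambda$, the primes $p$ for which*
$$\nu_\ell(p;n,\lambda)\ \ge\ p^{1-\varepsilon}$$
*have upper density at least $1-\varepsilon$.*

*(ii) Assume the generalised Riemann hypothesis for Dedekind zeta functions (GRH). Then, for every $\ell$, $n$ and $\lambda$, this inequality holds for a set of primes $p$ of density one.*

For a typical conductor one can also treat all $\ell$ at once, unconditionally.

**Theorem 1.6**

*Fix $n$, $\lambda$ and $0<\varepsilon<1$. For every prime $p$ outside a set of upper density at most $\varepsilon$, there are at most $CnN\varepsilon^{-12}$ primes $\ell\nmid p(p-1)$ such that $\nu_\ell(p;n,\lambda)<p^{1-\varepsilon}$.*

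Let $A_1(p)$ be the class group of $\mathbf Q(\mu_p)$, and put $A_n(p)=K_{2n-2}(\mathbf Z[\mu_p])$ for $n\ge2$. Write
$$A_n(p)_{\ell,\chi}=A_n(p)\otimes_{\mathbf Z[G],\chi}\overline{\mathbf Z}_\ell .$$

**Corollary 1.7**

*Let $\ell\notin E(\varepsilon)$ be an odd prime and let $n\ge1$. For a set of primes $p$ of upper density at least $1-\varepsilon$, there are at least $p^{1-\varepsilon}$ characters $\chi$ with*
$$\chi(-1)=(-1)^n\qquad\text{and}\qquad A_n(p)_{\ell,\chi}=0 .$$
*Under GRH this holds for every odd $\ell$ and a set of $p$ of density one.*

The argument has three steps.

- In §2 we show that a short list of dilates of a rational function stays linearly independent on the primitive $p$-th roots of unity modulo $\ell$. This is Sinnott's method [13] combined with Dirichlet's box principle.
- In §3 we use a difference operator to find one unit value at a character whose order is divisible by all the large prime factors of $p-1$. Its Frobenius conjugates are units too, an observation that is also basic to [5], [15] and [16].
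- In §4 we show that the Frobenius orbit usually has length at least $p^{1-\varepsilon}$. Orders modulo $p-1$ were studied by Kurlberg and Pomerance [10]. To get close to $p$ without GRH we use several bases at once, following Matthews [11], Gupta and Murty [6] and Heath-Brown [8].

## 2 Dilates of a rational function

**2.1** Put
$$R(X)=\sum_{k\ge1}\lambda(k)k^{n-1}X^k=\Big(X\frac{d}{dX}\Big)^{n-1}\ \frac{\sum_{k=1}^N\lambda(k)X^k}{1-X^N}.$$
By induction on $n$,
$$R(X)=\frac{Q(X)}{(1-X^N)^n}=X+O(X^2),\qquad Q\in\mathbf Z[\lambda][X],\quad \deg Q\le nN. \tag{2.1.1}$$

Let $w=(-1)^n\lambda(-1)$. Then
$$R(X^{-1})=wR(X)+b, \tag{2.1.2}$$
where $b=-1$ if $n=N=1$ and $b=0$ otherwise. For $n=1$ this follows on replacing $k$ by $N-k$ in the numerator. The general case follows because $X\,d/dX$ changes sign under $X\mapsto X^{-1}$.

Throughout §§2–3 assume that $\ell\ne p$. Put $\zeta=e^{2\pi i/p}$ and
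$$f(a)=R(\zeta^a)\qquad(a\in G).$$
Since $1-\zeta^{aN}$ divides $p$, the number $p^nf(a)$ is an algebraic integer. In particular $f(a)$ is $\ell$-integral. A bar will denote reduction to the residue field $\overline{\mathbf F}_\ell$.

**Lemma 2.2**

*Let $\chi\neq1$ and let $\tau(\chi^{-1})=\sum_{a\in G}\chi^{-1}(a)\zeta^a$ be the Gauss sum. Then*
$$\sum_{a\in G}\chi^{-1}(a)f(a)=\tau(\chi^{-1})\,L(1-n,\lambda\chi).$$

**Proof**

Put $\psi=\lambda\chi$. Since $\chi$ is primitive, for $t<0$ we have
$$\sum_{a\in G}\chi^{-1}(a)R(\zeta^ae^t)=\tau(\chi^{-1})\Big(\frac d{dt}\Big)^{n-1}\sum_{k\ge1}\psi(k)e^{kt}.$$
By the definition of the generalised Bernoulli numbers, for small $t<0$ the last sum equals
$$-\sum_{j\ge1}B_{j,\psi}\,\frac{t^{j-1}}{j!}.$$
There is no term with $j=0$, because $\psi\ne1$. Now let $t\to0$ and use $L(1-n,\psi)=-B_{n,\psi}/n$ ([17] Theorem 4.2). □

The Gauss sum divides $p$, so it is an $\ell$-unit.

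**Proposition 2.3**

*Let $h_1,\dots,h_m\in G$ satisfy $h_i\ne\pm h_j$ for $i\ne j$, and suppose that $(2mnN)^m<p$. Then the $m$ functions $a\mapsto\bar f(h_ia)$ on $G$ are linearly independent over $\overline{\mathbf F}_\ell$.*

**Proof**

Suppose that $\sum_ic_i\bar f(h_ia)=0$ for all $a\in G$.

Put $T=2mnN$ and divide $(\mathbf R/\mathbf Z)^m$ into $T^m$ half-open cubes of side $1/T$. Since $T^m<p$, two of the $p$ points $(th_1/p,\dots,th_m/p)$, $t\in\mathbf Z/p$, lie in the same cube. Subtracting, we find $t\in G$ and integers $u_i$ with
$$th_i\equiv\pm u_i \pmod p,\qquad 0<u_i<p/T.$$
The $u_i$ are distinct, because $h_i\ne\pm h_j$.

Replace $a$ by $ta$ and apply (2.1.2). This gives $c_0'\in\overline{\mathbf F}_\ell$ and $c_i'=\pm c_i$ such that
$$\Phi(X)=c_0'+\sum_{i=1}^m c_i'\,\bar R(X^{u_i})$$
vanishes at $\bar\zeta^a$ for every $a\in G$. These $p-1$ points are distinct, since $\ell\ne p$.

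By (2.1.1), $\Phi(X)\prod_i(1-X^{Nu_i})^n$ is a polynomial of degree at most
$$nN\sum_iu_i<\frac p2 .$$
It must therefore be zero, and so $\Phi=0$ in $\overline{\mathbf F}_\ell[[X]]$.

If some $c_i$ is non-zero, choose such an $i$ with $u_i$ minimal. Since $R=X+O(X^2)$, the coefficient of $X^{u_i}$ in $\Phi$ is $c_i'\ne0$. This is a contradiction. □

## 3 Unit values at characters of large order

**3.1** For $D$ prime to $\ell$, write $\operatorname{ord}_D(\ell)$ for the order of $\ell$ in $(\mathbf Z/D)^*$. The next result holds for every $\ell\neq p$, including $\ell=2$.

**Theorem 3.2**

*Let $\ell^e$ be the exact power of $\ell$ dividing $p-1$. Let $D>1$ be a squarefree divisor of $p-1$ which is prime to $2\ell$ and has $j$ prime factors. Put $m=2^j\ell^e$ and suppose that $(2mnN)^m<p$. Then:*

*(i) there is a character $\chi$ of $G$, of order divisible by $D$, such that $\frac12L(1-n,\lambda\chi)$ is an $\ell$-unit;*

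*(ii) $\nu_\ell(p;n,\lambda)\ge\operatorname{ord}_D(\ell)/N$.*

**Proof**

For each prime $r\mid D$ choose $h_r\in G$ of order $r$. For a set $I$ of prime factors of $D$ put $h_I=\prod_{r\in I}h_r$. Define
$$g(a)=\sum_I(-1)^{j-|I|}f(h_Ia).$$
The coefficients sum to zero, so (2.1.2) gives $g(-a)=wg(a)$.

Let $P\subset G$ be the subgroup generated by $-1$ and the Sylow $\ell$-subgroup. Then $[G:P]$ is prime to $\ell$ and $|P/\{\pm1\}|\le\ell^e$. Choose a character $\chi_0$ of $P$ with $\chi_0(-1)=w$, and set
$$\phi(a)=\sum_{\eta\in P/\{\pm1\}}\chi_0^{-1}(\eta)\,g(\eta a).$$
The summands do not depend on the choice of representatives. The function $\phi$ is $\ell$-integral and satisfies $\phi(\eta a)=\chi_0(\eta)\phi(a)$ for $\eta\in P$.

There are at most $m$ elements $\eta h_I$ with $\eta$ running through representatives of $P/\{\pm1\}$. They are distinct up to sign, because $D$ is prime to $|P|$. In $\phi(a)$ each $f(\eta h_Ia)$ has a root of unity as coefficient. Proposition 2.3 therefore shows that $\bar\phi\ne0$.

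For a character $\chi$ of $G$ extending $\chi_0$, put
$$\hat\phi(\chi)=\sum_{a\in G/P}\chi^{-1}(a)\phi(a).$$
These numbers are $\ell$-integral, and Fourier inversion gives
$$\phi(a)=\frac1{[G:P]}\sum_{\chi|_P=\chi_0}\hat\phi(\chi)\chi(a).$$
Hence $\hat\phi(\chi)$ is an $\ell$-unit for at least one such $\chi$. On the other hand,
$$\hat\phi(\chi)=\frac12\sum_{a\in G}\chi^{-1}(a)g(a)=\frac12\prod_{r\mid D}\big(\chi(h_r)-1\big)\sum_{a\in G}\chi^{-1}(a)f(a).$$
It follows that $\chi(h_r)\ne1$ for every $r\mid D$, so $D$ divides the order of $\chi$. Each $\chi(h_r)-1$ divides $r$ and is therefore an $\ell$-unit. Lemma 2.2 now proves (i).

For (ii), let $\sigma\in G(\overline{\mathbf Q}_\ell/\mathbf Q_\ell(\lambda))$. The number $B_{n,\lambda\chi}$ is a rational linear combination of values of $\lambda\chi$, with coefficients depending only on $n$ and $Np$. Therefore
$$\sigma\big(L(1-n,\lambda\chi)\big)=L(1-n,\lambda\chi^\sigma).$$
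Since $\sigma$ preserves valuations and the order of $\chi$, every $\chi^\sigma$ is counted by $\nu_\ell(p)$. The number of these characters is
$$[\mathbf Q_\ell(\lambda,\chi):\mathbf Q_\ell(\lambda)]\ \ge\ \frac{[\mathbf Q_\ell(\mu_D):\mathbf Q_\ell]}{[\mathbf Q_\ell(\lambda):\mathbf Q_\ell]}\ \ge\ \frac{\operatorname{ord}_D(\ell)}N .\qquad\square$$

## 4 The length of the Frobenius orbit

**4.1** In this section $p,q,r,s,\ell$ denote primes. Implied constants are absolute unless indicated otherwise. We use three known results.

(a) *The Brun–Titchmarsh inequality* [12]. For $1\le d<y$,
$$\pi(y;d,1)\le\frac{2y}{\varphi(d)\log(y/d)}.$$
We also use the trivial bound $\pi(y;d,1)\le y/d$.

(b) *The upper bound sieve for prime pairs* ([7] Theorem 3.12). For $d\ge1$ and $y\ge2$, the number of primes $r\le y$ for which $dr+1$ is prime is
$$\ll \frac d{\varphi(d)}\cdot\frac{y}{(\log y)^2}.$$

(c) *A theorem of Erdős and Murty* [4]. Assume GRH, and fix $\ell$ and $\gamma>0$. Then the primes $r$ with $\operatorname{ord}_r(\ell)\le r^{1-\gamma}$ have density zero.

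Result (c) is used only for the statements which assume GRH.

Write $S_z(k)$ for the largest divisor of $k$ all of whose prime factors are at most $z$.

**Lemma 4.2**

*If $2\le z\le y^{1/4}$ then*
$$\sum_{p\le y}\log S_z(p-1)\ll\frac{y\log z}{\log y}.$$

**Proof**

The sum equals $\sum_{q\le z}\sum_{i\ge1}\pi(y;q^i,1)\log q$. By §4.1(a), the terms with $q^i\le\sqrt y$ contribute
$$\ll\frac y{\log y}\sum_{q\le z}\frac{\log q}q\ll\frac{y\log z}{\log y}.$$
By the trivial bound, the others contribute at most $2\sqrt y\sum_{q\le z}\log q\ll y^{3/4}$. □

The next lemma is the counting argument of [6] and [11], with the dependence on the bases made explicit.

**Lemma 4.3**

*Let $\ell_1,\dots,\ell_k\le B$ be distinct primes and let $y\ge1$. The number of primes $r\notin\{\ell_1,\dots,\ell_k\}$ for which the $\ell_i$ generate a subgroup of $(\mathbf Z/r)^*$ of order at most $y$ is at most*
$$3^kk\,y^{1+1/k}\log_2B .$$

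**Proof**

There are more than $y$ products $\prod\ell_i^{a_i}$ with $0\le a_i\le y^{1/k}$, so two of them are congruent modulo $r$. Hence $r$ divides the numerator of $\prod\ell_i^{b_i}-1$ for some non-zero integer vector $(b_i)$ with $|b_i|\le y^{1/k}$.

There are at most $3^ky$ such vectors. Each numerator is a non-zero integer of absolute value at most $B^{ky^{1/k}}$, so it has at most $ky^{1/k}\log_2B$ prime factors. □

**Proposition 4.4**

*There is an absolute constant $0<c\le1/4$ with the following property. Let $0<\varepsilon<1$ and put*
$$\delta=c\varepsilon^2,\qquad \kappa=\delta^6/12 .$$
*For $p\le x$ let $D_x(p)$ be the product of the distinct primes $r>x^\delta$ which divide $p-1$.*

*(i) For all sufficiently large $x$ there is a set $\mathcal P_x$ of at least $(1-\varepsilon)\pi(x)$ primes in $(x/\log x,\,x]$ such that, for each $p\in\mathcal P_x$,*
$$\operatorname{ord}_{D_x(p)}(\ell)\ge x^{1-\varepsilon} \tag{4.4.1}$$
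*for all primes $\ell\le x^\kappa$, with at most $2\delta^{-6}$ exceptions.*

*(ii) Assume GRH and fix $\ell$. For large $x$ the set $\mathcal P_x$ may be chosen so that (4.4.1) holds for this $\ell$ and every $p\in\mathcal P_x$.*

**Proof**

Put $\gamma=\delta^3$ and $k=\lceil2/\gamma\rceil$. Then $1/k\le\gamma/2$ and $k\kappa\le\gamma/4$. Call $(r,s)$ a *pair for $p$* if
$$r\mid p-1,\quad r>x^\delta,\qquad s\mid r-1,\quad s>x^\gamma .$$
We shall show that the product of the primes $s$ is usually almost as large as $p$, and that it usually divides the order of $\ell$. First discard the $o(\pi(x))$ primes $p\le x/\log x$. Then discard four further sets.

*Step 1: very large prime factors.* Discard $p$ if $p-1=dr$ with $r>x^{1-\delta}$. Here $d<x^\delta$. By §4.1(b), the number of such $p$ is
$$\ll\frac x{(\log x)^2}\sum_{d<x^\delta}\frac1{\varphi(d)}\ll\delta\,\pi(x).$$

*Step 2: large smooth parts.* Put
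$$U(p)=S_{x^\delta}(p-1)\prod_{\substack{r\mid p-1\\ x^\delta<r\le x^{1-\delta}}}S_{x^\gamma}(r-1).$$
By Lemma 4.2 and §4.1(a),
$$\sum_{p\le x}\log U(p)\ll\delta x+\frac x{\delta\log x}\sum_{x^\delta<r\le x^{1-\delta}}\frac{\log S_{x^\gamma}(r-1)}r .$$
Cover the range of $r$ by $O(\log x)$ intervals $(Y/2,Y]$ with $x^\delta<Y\le2x$. We have $x^\gamma\le Y^{1/4}$, so by Lemma 4.2 each interval contributes $\ll\gamma\log x/\log Y\le\gamma/\delta$ to the last sum. Therefore
$$\sum_{p\le x}\log U(p)\ll\delta x+\gamma\delta^{-2}x=2\delta x.$$
Discard $p$ if $U(p)>x^{\varepsilon/2}$. This removes $\ll(\delta/\varepsilon)\pi(x)$ primes.

*Step 3: repeated primes.* Discard $p$ in each of the following cases:

- $r^2\mid p-1$ for some $r>x^\delta$;
- $s^2\mid r-1$ for some pair $(r,s)$;
- there are pairs $(r,s)$ and $(r',s)$ with $r\ne r'$.

The sum of $1/r$ over $r\le x$ with $r\equiv1\pmod d$ is at most $(1+\log x)/d$. By the trivial bound, the number of primes removed is at most
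$$x\sum_{r>x^\delta}\frac1{r^2}+2x(1+\log x)^2\sum_{s>x^\gamma}\frac1{s^2}=o(\pi(x)).$$

*Step 4: many small power residues.* Call a prime $r\in(x^\delta,x]$ *special* if, for some $s\mid r-1$ with $s>x^\gamma$, at least $k$ primes $\ell\le x^\kappa$ are $s$-th powers modulo $r$.

Suppose that $r\in(Y/2,Y]$ is special, where $x^\delta<Y\le2x$. Then $k$ of these primes generate a subgroup of order at most $(r-1)/s\le Yx^{-\gamma}$. There are at most $x^{k\kappa}\le x^{\gamma/4}$ choices of the $k$ primes. By Lemma 4.3, the number of special primes in $(Y/2,Y]$ is
$$\ll_\delta\ x^{\gamma/4}\,(Yx^{-\gamma})^{1+1/k}\log x\ \ll_\delta\ Yx^{-\gamma/4}\log x .$$
Hence
$$\sum_{r\text{ special}}\frac1r\ll_\delta x^{-\gamma/4}(\log x)^2 .$$
Discard $p$ if $p-1$ has a special prime factor. By the trivial bound this removes $o(\pi(x))$ primes.

Altogether we have removed $\big(O(\delta/\varepsilon)+o(1)\big)\pi(x)$ primes. Choose $c$ so small that this is less than $\varepsilon\pi(x)/2$ for large $x$. Let $\mathcal P_x$ be the set which remains.

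Now let $p\in\mathcal P_x$. By Step 3, the primes $s$ which occur in the pairs for $p$ are distinct. Let $W$ be their product. There are at most $1/\delta$ primes $r\mid D_x(p)$, and $r-1\ge r/2$ for each. Steps 1–3 therefore give, for large $x$,
$$W=\prod_{r\mid D_x(p)}\frac{r-1}{S_{x^\gamma}(r-1)}\ \ge\ \frac{p-1}{2^{1/\delta}\,U(p)}\ \ge\ x^{1-\varepsilon}.$$

Since $W\le x$, there are at most $1/\gamma$ pairs. By Step 4, for each pair $(r,s)$ at most $k-1<2/\gamma$ primes $\ell\le x^\kappa$ are $s$-th powers modulo $r$. Excluding all of these excludes at most $2\gamma^{-2}=2\delta^{-6}$ primes.

Any other $\ell\le x^\kappa$ is prime to $D_x(p)$, and $s\mid\operatorname{ord}_r(\ell)$ for every pair $(r,s)$. Hence $W$ divides $\operatorname{ord}_{D_x(p)}(\ell)$, which proves (i).

For (ii), note that if $\ell$ is an $s$-th power modulo $r$ for a pair $(r,s)$, then
$$\operatorname{ord}_r(\ell)\le rx^{-\gamma}\le r^{1-\gamma}.$$
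By §4.1(c) and partial summation, the sum of $1/r$ over the primes $r\in(x^\delta,x^{1-\delta}]$ with this property is $o(1)$. By §4.1(a), only $o(\pi(x))$ primes $p\le x$ have such an $r$ dividing $p-1$. Discard these as well. □

## 5 Proofs of the main results

**5.1** Fix $0<\varepsilon<1$. Apply Proposition 4.4 with $\varepsilon/2$ in place of $\varepsilon$, and let $\delta$, $\kappa$, $D_x(p)$ and $\mathcal P_x$ be the resulting data.

Let $\ell\le x^\kappa$ and $x/\log x<p\le x$. Suppose that
$$\operatorname{ord}_{D_x(p)}(\ell)\ge x^{1-\varepsilon/2} \tag{5.1.1}$$
and that the power of $\ell$ dividing $p-1$ is at most $\sqrt{\log p}$.

For large $x$, the integer $D=D_x(p)$ exceeds $1$, is prime to $2\ell$ and has at most $1/\delta$ prime factors. The integer $m$ of Theorem 3.2 is at most $2^{1/\delta}\sqrt{\log p}$. Hence $(2mnN)^m<p$ once $x$ is large in terms of $\varepsilon$, $n$ and $N$. For such $x$, Theorem 3.2(ii) gives
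$$\nu_\ell(p;n,\lambda)\ \ge\ x^{1-\varepsilon/2}/N\ \ge\ p^{1-\varepsilon}. \tag{5.1.2}$$

**5.2** *Proof of Theorem 1.5*

For a prime $\ell$ and large $x$, let $b_\ell(x)$ be the number of primes $p\le x$ such that $p\le x/\log x$ or (5.1.1) fails. Define
$$E(\varepsilon)=\Big\{\ell\ :\ \liminf_{x\to\infty}\frac{b_\ell(x)}{\pi(x)}>\varepsilon\Big\}.$$
This set does not depend on $n$ or $\lambda$.

Let $\mathcal L$ be a non-empty finite subset of $E(\varepsilon)$. For large $x$, Proposition 4.4(i) gives
$$\varepsilon|\mathcal L|\,\pi(x)<\sum_{\ell\in\mathcal L}b_\ell(x)\le\frac\varepsilon2|\mathcal L|\,\pi(x)+2\delta^{-6}\pi(x).$$
Therefore $|\mathcal L|\le4\delta^{-6}/\varepsilon$, and so $|E(\varepsilon)|\ll\varepsilon^{-13}$.

Now let $\ell\notin E(\varepsilon)$. Along some sequence $x\to\infty$ we have $b_\ell(x)\le(\varepsilon+o(1))\pi(x)$. For each $i$ the primes $p\equiv1\pmod{\ell^i}$ have density $1/\varphi(\ell^i)$. Hence the primes $p$ for which the power of $\ell$ in $p-1$ exceeds $\sqrt{\log p}$ have density zero. By §5.1, along our sequence (5.1.2) holds for at least $(1-\varepsilon-o(1))\pi(x)$ primes $p\le x$. This proves (i).

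Under GRH, Proposition 4.4(ii) gives $b_\ell(x)\le\varepsilon\pi(x)/2$ for every fixed $\ell$ and all large $x$. Thus the primes with $\nu_\ell(p)<p^{1-\varepsilon}$ have upper density at most $\varepsilon/2$. This set of primes grows as $\varepsilon$ decreases, so its upper density is zero. This proves (ii). □

**5.3** *Proof of Theorem 1.6*

It suffices to prove the assertion for $p\in\mathcal P_x$ with $x$ large. Let $\ell\nmid p(p-1)$, so that $\ell$ is odd. By Proposition 4.4(i) and §5.1, at most $2\delta^{-6}$ such primes $\ell\le x^\kappa$ are exceptional.

For $\ell>x^\kappa$ we compare sizes. Let $\mathcal X$ be the set of characters $\chi\ne1$ with $\chi(-1)=w$, so that $|\mathcal X|\ge(p-3)/2$. For $\chi\in\mathcal X$ put
$$\alpha_\chi=p^{n+1}L(1-n,\lambda\chi).$$
By §2.1 and Lemma 2.2, this is a non-zero algebraic integer. Since $|1-\zeta^a|\ge4/p$ for $a\in G$, all its conjugates have absolute value at most $Ap^{2n+2}$, where $A$ depends only on $n$ and $N$.

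The set $\mathcal X$ is Galois stable, so $\prod_{\chi\in\mathcal X}\alpha_\chi$ lies in $\mathbf Q(\lambda)$. Its norm to $\mathbf Q$ is a non-zero integer $Z$, and for large $x$
$$\log|Z|\le Np\log(Ap^{2n+2})\le5nNp\log x .$$

Suppose that $\ell>x^\kappa$ and $\nu_\ell(p)<p/4$. No $\chi\in\mathcal X$ has $\ell$-power order, so at least $p/5$ of the $\alpha_\chi$ are not $\ell$-units. For large $x$ we have $\ell>N$. Since also $\ell\nmid p-1$, the field $\mathbf Q(\lambda,\chi)$ is unramified at $\ell$. Each of these non-units therefore has $\ell$-adic valuation at least $1$, and so $v_\ell(Z)\ge p/5$.

It follows that the sum of $\log\ell$ over all such $\ell$ is at most $25nN\log x$. Hence there are at most $25nN/\kappa$ of them. Every other $\ell>x^\kappa$ under consideration has $\nu_\ell(p)\ge p/4\ge p^{1-\varepsilon}$. The total number of exceptions is at most
$$2\delta^{-6}+25nN/\kappa\ \ll\ nN\varepsilon^{-12}.\qquad\square$$

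**5.4** *Proof of Corollary 1.7*

Take $\lambda=1$ and $p\ne\ell$, and suppose that $\chi^{-1}$ is counted by $\nu_\ell(p)$. Then $\chi(-1)=(-1)^n$. By Theorem 1.5 it is enough to show that $A_n(p)_{\ell,\chi}=0$. For this we exhibit an annihilator of $A_n(p)\otimes\mathbf Z_\ell$ whose image under $\chi$ is a unit.

When $n=1$, the element $p\Theta_p(1)$ is such an annihilator, by Stickelberger's Theorem ([17] Theorem 6.10). Indeed, it differs from $-\sum_{a=1}^{p-1}a\sigma_a^{-1}$, where $\sigma_a(\zeta)=\zeta^a$, by a $\mathbf Z_\ell$-multiple of the norm element, and the norm kills the class group.

When $n\ge2$ we use the Coates–Sinnott relation, now known for odd $\ell$ ([9]; see also [2] Corollary 4.6):
$$\Theta_p(n)\cdot\operatorname{ann}_{\mathbf Z_\ell[G]}H^0\big(\mathbf Q(\mu_p),\mathbf Q_\ell/\mathbf Z_\ell(n)\big)\ \subseteq\ \operatorname{ann}_{\mathbf Z_\ell[G]}\big(K_{2n-2}(\mathbf Z[\mu_p])\otimes\mathbf Z_\ell\big).$$
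The fields $\mathbf Q(\mu_p)$ and $\mathbf Q(\mu_{\ell^\infty})$ are linearly disjoint, so $G$ acts trivially on this $H^0$. Thus $(\sigma-1)\Theta_p(n)$ is an annihilator, where $\sigma$ generates $G$. The order of $\chi(\sigma)$ is not a power of $\ell$, so $\chi(\sigma)-1$ is an $\ell$-unit. Hence $\chi\big((\sigma-1)\Theta_p(n)\big)$ is an $\ell$-unit. □

**Remark 5.5** Our results determine the exponent in Problem 1.2 up to $\varepsilon$, but they fall short of the expected asymptotic in three respects.

(i) They concern most conductors $p$, not all of them.

(ii) The proof bounds the size of $E(\varepsilon)$ without locating its elements, just as in [6] and [8]. Without GRH we cannot show that a particular prime, such as $3$, lies outside it.

(iii) The proof uses a single Frobenius orbit, and it does not give a positive proportion of the characters.
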